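\documentclass[DIV=12,numbers=enddot,leqno]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newenvironment{numpar}[1]{\refstepcounter{thm}\par\medskip\noindent\textbf{\thethm\ #1} --- }{\par\medskip}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Oo}{\mathcal O}\newcommand{\Dd}{\mathcal D}\newcommand{\Tt}{\mathcal T}\newcommand{\Hh}{\mathcal H}
\newcommand{\OE}{\Oo_{\mathcal E}}\newcommand{\Our}{\breve{\Oo}_{\mathcal E}}
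\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\bB}{\mathbf B}\newcommand{\bE}{\mathbf E}\newcommand{\bN}{\mathbf N}\newcommand{\bR}{\mathbf R}
\newcommand{\ku}{\mathrm{ku}}\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Ket}{K^{\text{\'et}}}\newcommand{\et}{{\text{\'et}}}
\newcommand{\cotimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\THH}{THH}\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\HC}{HC}\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\indcolim}{\mathop{\text{``}\mathrm{colim}\text{''}}}
\newcommand{\TCref}{\TC^{-,\mathrm{ref}}}

\title{Refined $\TC^-$ of varieties and $(\varphi,\Gamma)$-modules}
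\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract. --- }
The refinement of $\TC^-$ due to Efimov and Scholze can be non-trivial modulo~$p$ even on rational inputs. Meyer and Wagner computed its value on $\Q$ relative to $\KU$, and they hoped for a comparison between its values on varieties and étale cohomology with torsion coefficients.

We prove such a comparison. For every smooth variety $X$ over $\Q$, the homotopy groups of $\TCref(X\otimes\KU/\KU)/p^n$ are Fontaine's $(\varphi,\Gamma)$-modules of the étale $K$-groups of $X_{\Qbar}$. If $X$ is also proper, we determine the homotopy groups of the whole $p$-adic theory. It is a perfect complex, its stalk in characteristic~$p$ is the overconvergent $(\varphi,\Gamma)$-module, and its stalks at the $p$-power roots of unity are given by the Hodge filtration on de Rham cohomology.
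\end{abstract}

\tableofcontents

\section{Introduction}

The topological Hochschild homology of a variety over $\Q$ is a rational spectrum, so it can't detect any cohomology with torsion coefficients. The refinements of $\THH$ and $\TC^-$ constructed by Efimov and Scholze don't have this defect. Meyer and Wagner \cite{MW} computed refined $\TC^-$ of $\Q$ relative to $\ku$ and $\KU$. They regard the answer as the coefficient ring of a new cohomology theory for $\Q$-varieties~$X$. Their hope is that this theory can be compared to de Rham cohomology, and also to the étale cohomology of $X_{\Qbar}$ with torsion coefficients \cite[\S1.3]{MW}.

In this article we'll prove both comparisons for the theory over $\KU$, and we'll compute its $p$-adic version on all smooth proper varieties. The answer is a $(\varphi,\Gamma)$-module.

\subsection{Refined \texorpdfstring{$\TC^-$}{TC-} and its coefficients}

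Throughout, $p$ is an arbitrary prime.

\begin{numpar}{Refined $\TC^-$.}
By Efimov's rigidity theorem \cite{EfiRig}, every localising motive $M$ is the colimit of a canonical ind-object $\indcolim_i M_i$, whose transition maps are eventually trace-class. To refine an invariant, one applies it to each $M_i$ separately. We'll study
\[
R(M)\coloneqq\colim_i\bigl((\KU\otimes\THH(M_i))^\wedge_p\bigr)^{hS^1}.
\]
For a variety $X$ over $\Q$, the spectrum $R(X)$ consists of the global sections of $\TCref(X\otimes\KU/\KU)$, taken with $p$-complete coefficients. The completion is invisible modulo~$p^n$, so $R(X)/p^n$ is also the reduction of the integral theory from \cite{MW}.

Note that $R(X)$ is a module over $(\KU_p^\wedge)^{hS^1}$, whose homotopy ring is $\Z_p[[q-1]][\beta^{\pm1}]$. The group $\Gamma\coloneqq\Z_p^\times$ acts on everything through Adams operations, with $\gamma(q)=q^\gamma$ and $\gamma(\beta)=\gamma\beta$.
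\end{numpar}

\begin{numpar}{The coefficient ring.}\label{par:Coefficients}
Inside the analytic locus of $\Spa\Z_p[[q-1]]$, let $x_n$ be the point where $q$ is a primitive $p^n$-th root of unity, for $n\geq0$. These points converge to the point $x_\infty$ with residue field $\F_p((q-1))$. Put $Z\coloneqq\{x_0,x_1,\dotsc,x_\infty\}$. Meyer and Wagner show \cite[\S1.2]{MW} that
\[
\pi_*R(\Q)\cong\Oo(Z^\dagger)[\beta^{\pm1}],\qquad\text{where}\quad\Oo(Z^\dagger)\coloneqq\colim_{U\supseteq Z}\Oo(U).
\]
The stalk of this ring at $x_n$ is the ring $\Oo_n$ of convergent power series over $\Q_p(\zeta_{p^n})$ in the variable $\tau\coloneqq\log(q^{p^n})$. Its stalk at $x_\infty$ is
\[
\OE^\dagger\coloneqq\colim_s\Z_p[[q-1]]\bigl\langle p/(q-1)^s\bigr\rangle\bigl[1/(q-1)\bigr],
\]
the ring of overconvergent Laurent series. Its $p$-completion is $\OE\coloneqq\Z_p((q-1))^\wedge_p$.
\end{numpar}

\subsection{What's \texorpdfstring{$R(X)$ modulo $p$}{R(X) modulo p}?}

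\begin{numpar}{Fontaine's functors.}\label{par:Fontaine}
Let $C$ be the completion of $\Qbar_p$ and fix an embedding $\Qbar\subseteq C$. Let $G\coloneqq\Gal(\Qbar_p/\Q_p)$, and let $H$ be the kernel of the cyclotomic character $\chi\colon G\to\Gamma$. A generator $\epsilon\in\Z_p(1)$ defines an embedding $\OE\subseteq W(C^\flat)$ by $q\mapsto[\epsilon]$. Let $\Our\subseteq W(C^\flat)$ be the completed maximal unramified extension of $\OE$. By the theory of the field of norms \cite{Win}, its Galois group is~$H$. We also put
\[
W(C^\flat)^\dagger\coloneqq\colim_s\Ainf\bigl\langle p/(q-1)^s\bigr\rangle\bigl[1/(q-1)\bigr],\qquad\Our^\dagger\coloneqq\Our\cap W(C^\flat)^\dagger.
\]
All these rings are discrete valuation rings with uniformiser~$p$. Removing a dagger amounts to completing, and $(\Our^\dagger)^H=\OE^\dagger$; see \cite{CC}. For a finitely generated $\Z_p$-module $T$ with continuous $G$-action, one defines
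\[
D(T)\coloneqq(T\otimes_{\Z_p}\Our)^H,\qquad D^\dagger(T)\coloneqq(T\otimes_{\Z_p}\Our^\dagger)^H.
\]
Fontaine \cite{Fon} proved that $D$ is an exact equivalence onto the category of étale $(\varphi,\Gamma)$-modules.
\end{numpar}

We write $\Ket\coloneqq L_{K(1)}K$. By Thomason's theorem \cite{Tho}, this is étale $K$-theory on the varieties we'll consider.

\begin{thm}\label{thm:Etale}
Let $X$ be a smooth variety over $\Q$. For all $n\geq1$ and $j\in\Z$ there are $\Gamma$-equivariant isomorphisms of $\OE$-modules, natural in $X$,
\[
\pi_j\bigl(R(X)/p^n\bigr)\cong D\bigl(\Ket_j(X_{\Qbar};\Z/p^n)\bigr),\qquad\pi_j\bigl(R(X)^\wedge_p\bigr)\cong D\bigl(\Ket_j(X_{\Qbar};\Z_p)\bigr).
\]
\end{thm}

There's no assumption on properness or on the reduction of $X$ at~$p$. The theorem shows that the left-hand sides are finitely generated and carry a natural Frobenius. Together with this Frobenius, they recover the étale $K$-groups with their action of the decomposition group. To get from $K$-theory to cohomology, one sheafifies:

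\begin{cor}\label{cor:Cohomology}
Let $\Hh_j$ be the étale sheaf on $X$ associated to $V\mapsto\pi_j(R(V)/p^n)$. Then $\Hh_j=0$ for odd $j$, and
\[
H^s_\et(X,\Hh_{2r})\cong D\bigl(H^s_\et(X_{\Qbar},\Z/p^n(r))\bigr).
\]
These groups form the $E_2$-page of a spectral sequence converging to $\pi_{2r-s}(R(X)/p^n)$.
\end{cor}

The complex $\mathrm R\Gamma_\et(X,\Hh_0)$ is the weight zero part of the étale-local double speed Whitehead filtration. It's the natural candidate for the reduction modulo~$p^n$ of the cohomology theory $\mathrm R\Gamma_{\KU}(X)$ envisioned in \cite[\S1.3]{MW}.

\subsection{Smooth proper varieties}

For proper $X$ we can go beyond the $p$-completion. Recall that $\HP_j(X)\cong\bigoplus_rH^{2r-j}_{\mathrm{dR}}(X/\Q)$. It has a filtration $\Fil^k\HP_j(X)$, given on the $r$-th summand by step $k+r$ of the Hodge filtration.

\begin{thm}\label{thm:Proper}
Let $X$ be a smooth proper variety over $\Q$.
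\begin{enumerate}
\item $R(X)$ is a perfect $R(\Q)$-module, and $R(X\times Y)\simeq R(X)\otimes_{R(\Q)}R(Y)$ for every variety $Y$. Each $\pi_jR(X)$ is a finitely presented $\Oo(Z^\dagger)$-module.
\item The stalk of $\pi_jR(X)$ at $x_\infty$ is $D^\dagger\bigl(\Ket_j(X_{\Qbar};\Z_p)\bigr)$.
\item For every $n\geq0$, the stalk of $\pi_jR(X)$ at $x_n$ is
\[
\sum_k\Fil^k\HP_j(X)\otimes_\Q\tau^{-k}\Oo_n\ \subseteq\ \HP_j(X)\otimes_\Q\Oo_n[1/\tau].
\]
\end{enumerate}
These identifications are natural and $\Gamma$-equivariant. Parts (a) and (c) hold for every smooth proper dg category over $\Q$.
\end{thm}

A finitely presented module is determined by its stalk at $x_\infty$ away from finitely many of the $x_n$. So Theorem~\ref{thm:Proper} describes $\pi_jR(X)$ completely. For large $n$, parts (b) and (c) give two descriptions of the stalk at $x_n$. In view of \cite{Ber}, their agreement is a form of the $p$-adic de Rham comparison theorem.

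\begin{exm}
Let $F$ be a number field. The stalk of $\pi_0R(F)$ at $x_n$ is $F\otimes_\Q\Oo_n$, whereas $\pi_0R(F)/p$ is the product of the fields of norms of the factors of $F\otimes_\Q\Q_p(\mu_{p^\infty})$. So refined $\TC^-$ constructs the field of norms, however ramified $F$ may be at~$p$.
\end{exm}

\begin{numpar}{Relation to earlier work.}
Efimov and Scholze first considered refinements over the base $\Oo_C$; see \cite[\S1.1]{MW}. The closest result to ours is due to Matsumoto \cite{Mat}, who works in that setting. For a smooth proper category over a $p$-adic field, he shows that the rationalised homotopy groups of $K(1)$-local refined $\TC$ are de Rham representations. His theory lives over the perfect ring $\Ainf$.

What's new here is the computation of the theory over $\KU$, the comparison with étale $K$-theory for all smooth varieties and with torsion coefficients, and the appearance of the imperfect period rings. We take two things from \cite{Mat}. First, the combination of Nakayama's lemma with ghost maps in Theorem~\ref{thm:Finiteness} follows \cite[\S2.2]{Mat}. Second, we use his overconvergence theorem for Theorem~\ref{thm:Proper}(b), and only there. The idea of producing period maps from $K$-theory classes goes back to Nizioł \cite{Niz}.

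We don't treat singular varieties. Nor do we construct the integral even filtration or the Habiro descent proposed in \cite[\S1.3]{MW}.
\end{numpar}

\subsection{Overview of this article}

In \S\ref{sec:Finiteness} we show that dualisable ind-objects over suitable rational localisations are perfect. In \S\ref{sec:SmoothProper} we deduce Theorem~\ref{thm:Proper}(a), and we use the cyclotomic structure on $\THH$ to prove Theorem~\ref{thm:Proper}(c).

The étale comparison is proved in \S\ref{sec:Periods}. There's no ring map from $\KU$ to $\THH(\Oo_C;\Z_p)$, but both receive a map from $\ku$. We construct a rational localisation of $\ku^{hS^1}$ which is small enough for our finiteness theorem to apply, and large enough to link the two theories. This yields a period isomorphism over $W(C^\flat)$. Applying it to number fields then shows that the periods are separable.

\begin{numpar}{Notation and conventions.}
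Varieties are separated schemes of finite type, and $K$ is non-connective $K$-theory. We use the same symbol for a ring, scheme or dg category and for its localising motive. Quotients and completions of spectra are derived. We form $\Ind(-)$ of large $\infty$-categories in a larger universe. From \S\ref{sec:SmoothProper} on, $\ku$ and $\KU$ are implicitly $p$-completed, and $\mu\coloneqq q-1$.
\end{numpar}

\section{Rational localisations and a finiteness theorem}\label{sec:Finiteness}

Refined invariants are ind-objects whose terms usually have infinite rank. In this section we'll show that dualisability nevertheless forces finiteness over certain coefficient rings. For analogous results in algebraic settings, see \cite{And,EfiLim}.

\subsection{Ind-objects of complete modules}

\begin{numpar}{Setup.}\label{par:Setup}
Let $\Lambda$ be an even $\mathbb E_\infty$-ring such that $\pi_*\Lambda$ is a noetherian graded domain of finite global dimension~$d$. Suppose $\Lambda$ is complete for a homogeneous ideal $I\subseteq\pi_*\Lambda$. Let $\Dd(\Lambda)$ be the $\infty$-category of $I$-complete modules, with the completed tensor product~$\cotimes$.

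We'll work in $\Ind\Dd(\Lambda)$, whose tensor product we denote by~$\otimes$. Complete modules are regarded as constant ind-objects, and so they're compact. For an ind-object $\bN$, we let $|\bN|\coloneqq\Hom(\Lambda,\bN)$ be the colimit of its terms in spectra. If $P\in\Dd(\Lambda)$ and $\varpi\in\pi_0\Lambda$, then $P[1/\varpi]$ is the \emph{formal} colimit along $\varpi$. Thus every map $P'\to P[1/\varpi]$ from a complete module has the form $\varpi^{-m}g$ with $g\colon P'\to P$.

Let $\bB$ be a commutative algebra in $\Ind\Dd(\Lambda)$. We call a $\bB$-module $\bN$ \emph{perfect} if it lies in the thick subcategory generated by $\bB$. In this case $|\bN|$ is a perfect $|\bB|$-module, and for every $\bB$-module $\bN'$ we have
\begin{equation}\label{eq:Kunneth}
|\bN|\otimes_{|\bB|}|\bN'|\xrightarrow{\ \simeq\ }|\bN\otimes_{\bB}\bN'|.
\end{equation}
\end{numpar}

\begin{numpar}{Ghosts.}\label{par:Ghosts}
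A \emph{ghost} is a map of $\Lambda$-modules that vanishes on homotopy groups. Any composite of $d+1$ ghosts is null \cite{Chr}. In particular, an object of $\Ind\Dd(\Lambda)$ is zero as soon as its homotopy groups vanish as ind-objects.
\end{numpar}

\subsection{Rational localisations}

Fix a non-zero element $\varpi\in I$ of degree~$0$. For $f\in\pi_{2e}\Lambda$ and $a\geq1$, let $\Lambda\langle U\rangle$ be the completion of $\bigoplus_{i\geq0}\Sigma^{2ei}\Lambda\cdot U^i$, and put
\[
\Lambda\langle f/\varpi^a\rangle\coloneqq\cofib\bigl(\varpi^aU-f\colon\Sigma^{2e}\Lambda\langle U\rangle\longrightarrow\Lambda\langle U\rangle\bigr).
\]
A map from $\Lambda\langle U\rangle$ to a complete module is determined up to homotopy by the images of the $U^i$, and these can be chosen freely. We won't need a ring structure on $\Lambda\langle f/\varpi^a\rangle$, since one appears by itself after inverting $\varpi$ (compare \cite{BK}).

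\begin{lem}\label{lem:Localisation}
Put $B\coloneqq\Lambda\langle f/\varpi^a\rangle$ and $\bB\coloneqq B[1/\varpi]$.
\begin{enumerate}
\item $B$ is even, $\pi_*B\cong\pi_*\Lambda\langle U\rangle/(\varpi^aU-f)$, and $U$ induces an endomorphism of $B$ with $\varpi^aU\simeq f$.
\item If $P\in\Dd(\Lambda)$ admits a map $u\colon\Sigma^{2e}P\to P$ with $\varpi^au\simeq f$, then $P[1/\varpi]\to P\otimes\bB$ is an equivalence. In particular, $\bB$ is an idempotent algebra.
\item Let $\bE$ be a commutative algebra in $\Ind\Dd(\Lambda)$ in which $\varpi$ is invertible. Suppose its unit extends to a map of ind-objects $\pi_*B\to\pi_*\bE$. Then there's a unique algebra map $\bB\to\bE$, and it induces this extension.
\end{enumerate}
\end{lem}
\begin{proof}
The first two claims in (a) hold because $\pi_*\Lambda\langle U\rangle$ is a domain. The endomorphism $\varpi^aU-f$ of $B$ is null on $\Lambda\langle U\rangle$. So it factors through a map from an odd shift of $\Lambda\langle U\rangle$ to $B$, and any such map is null.

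For (b), note that $P\cotimes B$ is the cofibre of $\varpi^aU-f\simeq\varpi^a(U-u)$ on $P\cotimes\Lambda\langle U\rangle$. After inverting $\varpi$, we may use $U-u$ instead. On the uncompleted sum $\bigoplus_iP\cdot U^i$, the inclusion of $P\cdot U^0$ identifies the cofibre of $U-u$ with $P$. As $P$ is complete, this remains true after completion. Taking $P=B$ gives idempotence.

In (c), the extension gives a map $\Lambda\langle U\rangle\to\bE$ whose composite with $\varpi^aU-f$ is null. We obtain a unital map $B\to\bE$ inducing the extension, and hence a unital map $\bB\to\bE$. Thus $\bE$ is a retract of $\bE\otimes\bB$, so it's a module over the idempotent $\bB$. For such a module, unital maps and algebra maps from $\bB$ are unique.
\end{proof}

\begin{defi}
A \emph{chart} is an idempotent algebra of the form
\[
\Lambda\langle f_1/\varpi^{a_1}\rangle[1/\varpi]\otimes\dotsb\otimes\Lambda\langle f_k/\varpi^{a_k}\rangle[1/\varpi],
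\]
where $(\varpi,f_1,\dotsc,f_k)$ and $I$ have the same radical.
\end{defi}

\subsection{Dualisable modules are perfect}

\begin{thm}\label{thm:Finiteness}
Let $\bB$ be a chart. Then every dualisable $\bB$-module is perfect. If $\bB$ is instead a filtered colimit of charts, then every dualisable $\bB$-module is the base change of a perfect module over one of them.
\end{thm}
\begin{proof}
Dualisable modules are compact. So over a filtered colimit they descend to some stage, together with their duality data. We may thus assume that $\bB=B[1/\varpi]$ is a chart, where $B$ is the completed tensor product of the $\Lambda\langle f_i/\varpi^{a_i}\rangle$. Let $S$ be the $I$-adic completion of $\pi_*\Lambda[U_1,\dotsc,U_k]$. It's a noetherian graded ring, and $\pi_*B$ is finitely generated over it.

Call a complete module \emph{induced} if it has the form $B\cotimes P_0$. Every compact $\bB$-module is a retract of $P[1/\varpi]$ for some induced $P$. If $P$ is induced, then $\pi_*P$ is a derived $I$-complete $S$-module on which $\varpi^{a_i}U_i=f_i$. Put $a\coloneqq\max_ia_i$. We'll use two observations.
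\begin{enumerate}[label=(\roman*)]
\item If $g$ is any map between induced modules, then $\varpi^ag$ is $S$-linear on homotopy groups. Indeed, $\varpi^{a_i}(gU_i-U_ig)=gf_i-f_ig=0$, and linearity over the completion is automatic for derived complete modules.
\item If $P$ is induced, then $\varpi$ and the $f_i$ act nilpotently on $P/\varpi^n$, and so does every element of $I$. Hence $(P/\varpi^n)\otimes_\Lambda P'$ is already complete for every $P'$.
\end{enumerate}

\emph{Step 1: finite generation.} Let $\bN$ be dualisable. Write $\bN$ and its dual as retracts of $P[1/\varpi]$ and $P'[1/\varpi]$, with $P$ and $P'$ induced. Up to powers of $\varpi$, the coevaluation, the evaluation and the action of $\bB$ are represented by maps
\[
\eta\colon\Lambda\to P\cotimes P',\qquad\varepsilon\colon P'\cotimes P\to B,\qquad\alpha\colon P\cotimes B\to P.
\]
Put $e\coloneqq\varpi^b\,\alpha\circ(\mathrm{id}\otimes\varepsilon)\circ(\eta\otimes\mathrm{id})$ for some large $b\geq a$. By the triangle identity, the projector onto $\bN$ is $\varpi^{-c}e$ for some $c\geq0$. If $b$ is large enough, then $e^2\simeq\varpi^ce$. Let $V\coloneqq\pi_*P$ and $W\coloneqq e(V)$, which is an $S$-submodule by (i). We claim that $\varpi^cW$ is finitely generated.

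By (ii), the reduction of $\eta$ modulo $\varpi^{c+1}$ is a class in $\pi_0\bigl((P/\varpi^{c+1})\otimes_\Lambda P'\bigr)$. Now $P/\varpi^{c+1}$ is a filtered colimit of perfect $\Lambda$-modules. So this class comes from $Q\otimes_\Lambda P'$ for some perfect $Q\to P/\varpi^{c+1}$. It follows that the reduction of $e$ factors as
\[
P\longrightarrow Q\otimes_\Lambda B\longrightarrow P/\varpi^{c+1},
\]
where the second map is $\varpi^b$ times a map between induced modules. By (i), this map is $S$-linear on homotopy groups. Hence the image of $W$ in $V/\varpi^{c+1}V\subseteq\pi_*(P/\varpi^{c+1})$ is finitely generated.

Choose a finitely generated submodule $J\subseteq W$ with $W\subseteq J+\varpi^{c+1}V$. Since $e$ acts on $W$ by $\varpi^c$, applying $e$ gives $\varpi^cW\subseteq\varpi^cJ+\varpi^{c+1}W$. So $\varpi^cW/\varpi^cJ$ is $\varpi$-divisible. It's also derived $\varpi$-complete, and therefore zero. This proves the claim.

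\emph{Step 2: ghosts.} A finite set of generators of $\varpi^cW$ defines a map from a finite sum of shifts of $\bB$ to $\bN$. Its cofibre $\bN_1$ is again dualisable, and so it's a retract of $P_1[1/\varpi]$ with $P_1$ induced. Write the composite $P\to\bN\to\bN_1\to P_1[1/\varpi]$ as $\varpi^{-m}g$ with $g\colon P\to P_1$. Increasing $m$, we may assume that on homotopy groups $g$ is $S$-linear, kills the chosen generators, and satisfies $ge=\varpi^cg$. Then $\varpi^{2c}g(V)=g(\varpi^cW)=0$. After increasing $m$ once more, $g$ is a ghost.

Repeat the construction with $\bN_1$ to get $\bN_2$, and so on. The map $\bN\to\bN_{d+1}$ is represented by a composite of $d+1$ ghosts, so it's null by \ref{par:Ghosts}. Hence $\bN$ is a retract of the fibre of this map, and that fibre is perfect by construction.
\end{proof}

\section{Refined \texorpdfstring{$\TC^-$}{TC-} of smooth proper categories}\label{sec:SmoothProper}

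In this section we prove parts (a) and (c) of Theorem~\ref{thm:Proper}.

\subsection{Perfectness}

\begin{numpar}{Refinements as ind-objects.}\label{par:Refinements}
Let $\Mot$ be the $\infty$-category of localising motives over the sphere spectrum. It is rigid \cite{EfiRig}. Therefore the colimit functor $\Ind(\Mot)\to\Mot$ has a symmetric monoidal left adjoint $M\mapsto\indcolim_iM_i$; see \cite[\S1.2]{EfiLim}.

For $k\in\{\ku,\KU\}$ put $\Lambda_k\coloneqq k^{hS^1}$. Let $t\in\pi_{-2}\Lambda_k$ be the complex orientation with $\beta t=\mu$. Then
\[
\pi_*\Lambda_{\KU}=\Z_p[[\mu]][\beta^{\pm1}],\qquad\pi_*\Lambda_{\ku}=\Z_p[[\mu]][\beta,t]/(\beta t-\mu).
\]
Both rings satisfy the assumptions of \ref{par:Setup} with $I=(p,t)$. The functor
\[
T_k\colon\Mot\longrightarrow\Dd(\Lambda_k),\qquad T_k(M)\coloneqq\bigl((k\otimes\THH(M))^\wedge_p\bigr)^{hS^1}
\]
is symmetric monoidal \cite[\S3.1]{MW}. Hence so is $\bR_k(M)\coloneqq\indcolim_iT_k(M_i)$. By definition, $R(M)=|\bR_{\KU}(M)|$. Base change to $k$ preserves trace-class maps, so $\bR_k(M)$ is obtained from $\TCref(M\otimes k/k)$ by $p$-completing its terms. For $M=\Q$, these terms are already $p$-complete \cite[\S4.3]{MW}.

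Since $K$ and $\THH$ commute with filtered colimits, a lax monoidal transformation from either of them to a functor $L$ induces one to $M\mapsto\colim_iL(M_i)$. In particular, there's a trace map $K(M)\to|\bR_k(M)|$.
\end{numpar}

\begin{numpar}{Dualisable motives.}\label{par:Dualisable}
The motive $\Q$ is an idempotent algebra in $\Mot$. If $\Tt$ is a smooth proper dg category over $\Q$, then its motive is a dualisable $\Q$-module, and so $\bR_k(\Tt)$ is a dualisable $\bR_k(\Q)$-module. We'll twice use the standard fact that a monoidal transformation between symmetric monoidal functors is invertible on dualisable objects.
\end{numpar}

Let's now express the theorem of Meyer and Wagner in terms of charts. Put $\varpi\coloneqq\mu-p$ and $f_n\coloneqq p(q^{p^n}-1)$ for $n\geq1$, and let
\[
U_n\coloneqq\bigl\{|f_n|\leq|\varpi|^{p^n}\neq0\bigr\}\subseteq\Spa\Z_p[[\mu]],\qquad\bB(U_n)\coloneqq\Lambda_{\KU}\bigl\langle f_n/\varpi^{p^n}\bigr\rangle[1/\varpi].
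\]
Modulo $\varpi$, the element $f_n$ is a unit times a positive power of $p$. So $U_n$ is a rational subset, $\bB(U_n)$ is a chart, and $\pi_*|\bB(U_n)|=\Oo(U_n)[\beta^{\pm1}]$.

\begin{prop}\label{prop:Coefficients}
The $U_n$ form a basis of neighbourhoods of $Z$. Along a nested subsequence, we have $\bR_{\KU}(\Q)\simeq\colim_n\bB(U_n)$.
\end{prop}
\begin{proof}
The function $\varpi$ has no zeros on $Z$, and $f_n$ vanishes at $x_0,\dotsc,x_n$ and at $x_\infty$. At $x_m$ with $n<m<\infty$ we have $|\varpi|^{p^{m-1}(p-1)}=|p|$, so $|f_n|\leq|p|\leq|\varpi|^{p^n}$. Thus $Z\subseteq U_n$.

The complement of an open neighbourhood of $Z$ in the analytic locus is quasi-compact, and neither $p$ nor $\log q$ vanishes on it. So there's an $N$ such that $|\varpi|^N\leq|p|$ and $|q^{p^n}-1|\geq|p|^{n+N}$ hold on this complement for all $n$. Then $|f_n|\geq|\varpi|^{N(n+N+1)}$ there. Hence the complement misses $U_n$ once $p^n>N(n+N+1)$.

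Meyer and Wagner \cite[\S1.2 and \S4.3]{MW} prove that $\bR_{\KU}(\Q)$ is even and that $\pi_0\bR_{\KU}(\Q)\cong\Oo(Z^\dagger)$ as nuclear $\Z_p[[\mu]]$-algebras. As an ind-object of complete modules, $\Oo(Z^\dagger)$ consists of rings of definition of the $\Oo(U_n)$, with $\varpi$ formally inverted. So it's the colimit of the $\pi_0\bB(U_n)$. Lemma~\ref{lem:Localisation}(c) provides the transition maps between the $\bB(U_n)$, as well as an algebra map from their colimit to $\bR_{\KU}(\Q)$. This map is an isomorphism on ind-homotopy groups, so we conclude by \ref{par:Ghosts}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Proper}(a)]
Let $\Tt$ be a smooth proper dg category over $\Q$. By Theorem~\ref{thm:Finiteness} and Proposition~\ref{prop:Coefficients}, $\bR_{\KU}(\Tt)$ is the base change of a perfect module over some $\bB(U_n)$. This gives perfectness, and the Künneth formula follows from \eqref{eq:Kunneth}. The ring $\Oo(U_n)$ is noetherian, and its rational localisations are flat \cite{Hub}. So $\Oo(U_n)\to\Oo(Z^\dagger)$ is flat, and $\pi_jR(\Tt)$ is the base change of a finitely generated $\Oo(U_n)$-module.
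\end{proof}

The same argument shows that the stalks of $\Oo(Z^\dagger)$ and their completions are flat over it.

\subsection{The stalks at roots of unity}

Write $\pi_*\Q^{hS^1}=\Q[v]$ with $v$ in degree $-2$. For a smooth proper dg category $\Tt$ over $\Q$, the module $\HC^-_*(\Tt)$ is $v$-torsion free by Kaledin's theorem \cite{Kal}. The Hodge filtration is $\Fil^k\HP_j(\Tt)\coloneqq v^k\HC^-_{j+2k}(\Tt)$.

\begin{proof}[Proof of Theorem~\ref{thm:Proper}(c)]
Put $m\coloneqq p^n$, and let $\Phi_m(q)$ be the cyclotomic polynomial. We'll first treat the completed stalk, and then show that the comparison map converges.

\emph{Step 1: geometric fixed points.} Let $P$ be a $\KU$-module with $S^1$-action. Write $P^{\mathrm{geo}}$ for the geometric $C_m$-fixed points of the associated Borel-complete spectrum. They carry an action of $S^1/C_m$. For $n=0$ we have $P^{\mathrm{geo}}=P\simeq P^{hS^1}/\mu$. For $n\geq1$, one obtains $P^{\mathrm{geo}}$ from $P^{hC_m}\simeq P^{hS^1}/(q^m-1)$ by inverting the Euler class of the character $z\mapsto z^{m/p}$, or equivalently $q^{m/p}-1$. Define
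\[
Y(M)\coloneqq\colim_i\bigl((\KU\otimes\THH(M_i))^\wedge_p\bigr)^{\mathrm{geo}}.
\]
We have $\Oo(Z^\dagger)/\Phi_m(q)=\Q_p(\zeta_m)$, and for $n\geq1$ the element $q^{m/p}-1$ is a unit in this field. So for every $\Q$-module $M$ in $\Mot$ we get $Y(M)\simeq R(M)/\Phi_m(q)$. The Euler class of $S^1/C_m$ is $(q^m-1)/\beta$. Hence the natural map $R(M)\to Y(M)^{h(S^1/C_m)}$ is the $\Phi_m(q)$-adic completion.

\emph{Step 2: the completed stalk.} Recall that $\THH$ is a symmetric monoidal localising invariant with values in genuine cyclotomic spectra \cite{BM,ABGHLM}. So $\THH(M)$ agrees with its own geometric $C_m$-fixed points. By \ref{par:Refinements}, we obtain a lax monoidal transformation $\THH(M)\to Y(M)$. It's equivariant for $S^1\cong S^1/C_m$ and invariant under $\Gamma$. For smooth proper $\Tt$, it induces
\[
\HH(\Tt/\Q)\otimes_\Q Y(\Q)\longrightarrow Y(\Tt).
\]
Both sides are symmetric monoidal in $\Tt$, the right-hand side by part (a). So this map is an equivalence by \ref{par:Dualisable}.

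Now take homotopy fixed points. Since $\HH(\Tt/\Q)$ is a perfect complex, we get
\[
\pi_*R(\Tt)\otimes_{\Oo(Z^\dagger)}\widehat{\Oo}_n\cong\HC^-_*(\Tt)\otimes_{\Q[v]}\widehat{\Oo}_n[\beta^{\pm1}].
\]
The element $\beta v$ is a uniformiser of $\widehat{\Oo}_n$, and $\gamma(\beta v)=\gamma\beta v$ for $\gamma\in\Gamma$. The same is true for $\tau$, so $\beta v\in\Q_p^\times\cdot\tau$. The degree $j$ part of the right-hand side is generated by the elements $x\otimes\beta^{-k}=v^kx\otimes(\beta v)^{-k}$ with $x\in\HC^-_{j+2k}(\Tt)$. Hence it equals $\sum_k\Fil^k\HP_j(\Tt)\otimes\tau^{-k}\widehat{\Oo}_n$.

\emph{Step 3: convergence.} Let $N$ be the stalk of $\pi_jR(\Tt)$ at $x_n$. By Step 2, it's a finite free module over the discrete valuation ring $\Oo_n$. It remains to show that $\HP_j(\Tt)\subseteq\widehat N[1/\tau]$ is contained in $N[1/\tau]$.

Choose $\gamma\in1+p^{n+2}\Z_p$ with $\gamma\neq1$. It fixes $\Q_p(\zeta_m)$ and sends $\tau$ to $\gamma\tau$. In a basis of $N$, it acts by a matrix $A(\tau)=\sum_iA_i\tau^i$ with $|A_i|\leq\rho^i$ for some $\rho$ and all $i\geq1$. By Step 2, we can arrange that $A_0$ is diagonal, with entries $\gamma^a$ for finitely many integers $a$. An element of $\HP_j(\Tt)$ is $\gamma$-invariant, so its coordinate vector $y=\sum_ky_k\tau^k$ satisfies $y(\tau)=A(\tau)y(\gamma\tau)$. For large $k$, comparing coefficients gives
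\[
|y_k|\leq c_k\max_{i\geq1}\rho^i|y_{k-i}|,\qquad c_k\coloneqq\prod_a|1-\gamma^{k+a}|^{-1}.
\]
We have $|1-\gamma^{k+a}|=|1-\gamma|\,|k+a|$, and the $p$-adic valuation of $k!$ is at most $k$. So the partial products of the $c_k\geq1$ grow at most exponentially. The same is then true for $|y_k|$, which means that $y$ converges.
\end{proof}

\section{Periods}\label{sec:Periods}

In this section we compare the theory over $\KU$ with one over $\Oo_C$, using $\ku$ as a bridge. We put $\Lambda\coloneqq\Lambda_{\ku}$ and work in $\Ind\Dd(\Lambda)$. Note that $\bR_{\KU}(M)\simeq\bR_{\ku}(M)\otimes\Lambda_{\KU}$.

\subsection{A neighbourhood of \texorpdfstring{$p=0$}{p=0}}

For $s\geq1$ put
\[
\bB_s\coloneqq\Lambda\langle p/\mu^s\rangle[1/\mu]\otimes\Lambda\langle t^2/\mu\rangle[1/\mu],\qquad\bB^\dagger\coloneqq\colim_s\bB_s.
\]
The transition maps exist by Lemma~\ref{lem:Localisation}(b). The first factor cuts out a neighbourhood of $p=0$. The second factor ensures that $\bB_s$ is a chart, as $(\mu,p,t^2)$ has radical $(p,t)$. We'll see that it becomes redundant both over $\KU$ and over $\Oo_C$.

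\begin{lem}\label{lem:Boundary}
The algebra $\bB^\dagger$ has the following properties.
\begin{enumerate}
\item $\pi_*|\bB^\dagger|\cong\OE^\dagger[\beta^{\pm1}]$, and $|\bB^\dagger|\to|\bB^\dagger\otimes\Lambda_{\KU}|$ is an equivalence.
\item $\bB^\dagger$ is an algebra over $\bR_{\ku}(\Q)$.
\item The resulting map $\bR_{\KU}(\Q)\to\bB^\dagger\otimes\Lambda_{\KU}$ is an equivalence modulo~$p$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), let $U_1$ and $U_2$ be the variables in the two factors. They have degrees $0$ and $-4$. The degree~$0$ part of $\pi_*\Lambda[U_1,U_2]$ is $\Z_p[[\mu]][U_1,w]$ with $w\coloneqq\beta^2U_2$, and it meets the ideal $(t^n)$ in $(\mu^n)$. So the completion has degree~$0$ part $\Z_p[[\mu]]\langle U_1,w\rangle$. Inverting $\mu=\beta t$ makes $\beta$ invertible and turns the second relation into $w=\mu$. Therefore
\[
\pi_*|\bB_s|\cong\Z_p[[\mu]]\langle p/\mu^s\rangle[1/\mu][\beta^{\pm1}].
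\]
Over $\KU$ we have $t^2=\mu\cdot\mu\beta^{-2}$. By Lemma~\ref{lem:Localisation}(b), the second factor can then be omitted, and we get the same ring.

For (b), put $E_\alpha\coloneqq\TC^-((\ku\otimes\mathbb S/p^\alpha)/\ku)$. We need two facts from \cite[\S3.1 and \S4.3]{MW}. First, there's a cofibre sequence
\[
\indcolim_\alpha E_\alpha^\vee\longrightarrow\Lambda\longrightarrow\bR_{\ku}(\Q).
\]
Second, $\pi_*E_\alpha$ is a $\pi_*\Lambda$-algebra in which some power of $\mu$ is divisible by~$p$. It suffices to show $P\otimes\bB^\dagger\simeq0$ for $P\coloneqq E_\alpha^\vee$.

By the second fact, some power of $\mu$ is a ghost on $E_\alpha/p$. So $\mu$ is nilpotent on $E_\alpha/p$ by \ref{par:Ghosts}, and hence also on $P/p$. This means that $\mu^N\simeq py$ for some $N$ and some endomorphism $y$ of $P$. On $P\cotimes\Lambda\langle p/\mu^s\rangle$ with $s>N$ we get $\mu^N(1-\mu^{s-N}U_1y)\simeq0$. The term in brackets is an equivalence by $\mu$-completeness. So $\mu$ is nilpotent on this module, and $P\otimes\bB_s\simeq0$.

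For (c), note that $p$ is null on $\Lambda_{\KU}/p$, as this module is even. Hence $f_n$ is null on it too, and $\varpi\simeq\mu$. By Proposition~\ref{prop:Coefficients} and Lemma~\ref{lem:Localisation}(b), both sides reduce to $(\Lambda_{\KU}/p)[1/\mu]$.
\end{proof}

\subsection{From \texorpdfstring{$\ku$ to $\Oo_C$}{ku to OC}}

\begin{numpar}{The trace map for $\Oo_C$.}\label{par:OC}
There are equivalences of $\mathbb E_\infty$-rings $K(\Oo_C;\Z_p)\simeq K(C;\Z_p)\simeq\ku$; see \cite{Sus} and \cite[\S1.3]{HN}. From now on we take $K(\Oo_C;\Z_p)$ as our model for $\ku$, so that $G$ acts on it. An element $g\in G$ acts on $\pi_2$ by $\chi(g)$. Since $\mathbb E_\infty$-automorphisms of $\KU$ are determined up to homotopy by their effect on $\pi_2$ \cite{GH}, $g$ acts on $\KU$ by the Adams operation for $\chi(g)$. In particular, $H$ acts trivially on the homotopy groups of $R(M)$ and $R(M)/p^n$. Moreover, $G$ multiplies $\mu$ and $t$ by units, so it preserves the idempotent $\bB^\dagger$.

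The cyclotomic trace gives a $G$-equivariant map of cyclotomic $\mathbb E_\infty$-rings $\ku\to\THH(\Oo_C;\Z_p)$, where $\ku$ has the trivial cyclotomic structure. Thus we get a map $\Lambda\to\TC^-(\Oo_C;\Z_p)$. For every motive $M$, the natural map
\begin{equation}\label{eq:BaseChangeOC}
T_{\ku}(M)\cotimes\TC^-(\Oo_C;\Z_p)\longrightarrow\TC^-(M\otimes\Oo_C;\Z_p)
\end{equation}
is an equivalence, as one checks modulo $(p,t)$.

Put $\mu'\coloneqq[\epsilon^{1/p}]-1$ and $\xi\coloneqq([\epsilon]-1)/\mu'$. By \cite[\S6]{BMS}, we have $\pi_*\TC^-(\Oo_C;\Z_p)=\Ainf[u,u']/(uu'-\xi)$, with $u$ in degree $2$ and $u'$ in degree $-2$. The Bott element maps to a unit multiple of $\mu'u$; see \cite{Hes} and \cite[\S1.3]{HN}. Let $\Lambda_C$ be the $(p,\xi)$-completion of $\TC^-(\Oo_C;\Z_p)[1/u]$, so that $\pi_*\Lambda_C=\Ainf[u^{\pm1}]$. It's an $\mathbb E_\infty$-algebra in $\Dd(\Lambda)$ with $G$-action.
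\end{numpar}

\begin{lem}\label{lem:OC}
For a suitable choice of $\epsilon$, the map $\pi_0\Lambda\to\Ainf$ sends $q$ to $[\epsilon]$. Furthermore, $\pi_*|\bB^\dagger\otimes\Lambda_C|\cong W(C^\flat)^\dagger[\beta^{\pm1}]$.
\end{lem}
\begin{proof}
Being a complex orientation, $t$ maps to a unit multiple of $u'$. So $q-1=\beta t$ maps to a unit multiple of $\mu'\xi=[\epsilon]-1$. The cyclotomic Frobenius of $\ku$ sends $q$ to $q^p$, and the one on $\Ainf$ is the Witt vector Frobenius. Hence the image of $q$ is a Teichmüller lift $[\epsilon']$. As $[\epsilon']-1$ and $[\epsilon]-1$ differ by a unit, $\epsilon'$ is again a generator of $\Z_p(1)$. We rename it $\epsilon$, so that $\mu=\xi\mu'$.

We have $\xi\equiv(\mu')^{p-1}$ modulo $p$, and $p=\mu^sU_1$ on $\Lambda\langle p/\mu^s\rangle\cotimes\Lambda_C$. So $\xi$ is divisible by $\mu'$ on this module, and hence $\xi^2$ is divisible by $\mu$. Since $t$ is a unit multiple of $\xi/u$, Lemma~\ref{lem:Localisation}(b) lets us omit the second factor of $\bB_s$. What remains has homotopy ring $\Ainf\langle p/\mu^s\rangle[1/\mu][u^{\pm1}]$, in which $\beta$ is a unit.
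\end{proof}

\subsection{The period isomorphism}

For a $\Q$-module $M$ in $\Mot$, define
\[
R^\dagger(M)\coloneqq|\bR_{\ku}(M)\otimes\bB^\dagger|,\qquad R_C^\dagger(M)\coloneqq|\bR_{\ku}(M)\otimes\bB^\dagger\otimes\Lambda_C|.
\]
By \ref{par:Refinements} and \eqref{eq:BaseChangeOC}, there are compatible lax monoidal trace maps $K(M)\to R^\dagger(M)$ and $K(M\otimes\Oo_C)\to R_C^\dagger(M)$. The Bott element is invertible on both targets, so their $p$-completions are $K(1)$-local. Hence the trace maps induce
\[
\Ket(M)\longrightarrow R^\dagger(M)^\wedge_p,\qquad\Ket(M\otimes\Oo_C)\longrightarrow R_C^\dagger(M)^\wedge_p.
\]
For a variety $X$ over $\Q$, we have $X\otimes\Oo_C=X_C$. The next lemma will let us pass from proper varieties to arbitrary smooth ones.

\begin{lem}\label{lem:Open}
Let $X$ be a smooth variety over $\Q$. Then the motive $X/p$ lies in the thick subcategory of $\Mot$ generated by the $Y/p$, where $Y$ is smooth and projective over $\Q$.
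\end{lem}
\begin{proof}
Let $N\coloneqq\cofib(\Q\to\Q[x])/p\in\Mot$. By Tabuada's theorem \cite{Tab}, $K(-;\Z/p)$ is $\mathbb A^1$-invariant on all dg categories over $\Q$. So the colimit-preserving functor $M\mapsto K(N\otimes M)$ vanishes on motives of categories, and hence on all of $\Mot$. As $\Mot$ is rigid, the pairing $K(-\otimes-)$ makes it self-dual \cite[\S1.2]{EfiLim}. Thus $N\simeq0$.

It follows that $\mathcal A\mapsto\mathcal A/p\in\Mot$ is an $\mathbb A^1$-invariant localising invariant of dg categories over $\Q$. In characteristic~$0$, the value of any such invariant on a smooth variety lies in the triangulated subcategory generated by its values on smooth projective varieties \cite[Theorem~2.1]{TV}.
\end{proof}

\begin{prop}\label{prop:Periods}
Let $X$ be a smooth variety over $\Q$.
\begin{enumerate}
\item We have $R(X)/p^n\simeq R^\dagger(X)/p^n$, and its homotopy groups are finitely generated over $\OE$. There are natural $G$-equivariant isomorphisms
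\[
\pi_j\bigl(R(X)/p^n\bigr)\otimes_{\OE}W(C^\flat)\cong\pi_j\bigl(R_C^\dagger(X)/p^n\bigr)\cong\Ket_j(X_C;\Z/p^n)\otimes_{\Z_p}W(C^\flat).
\]
\item If $X$ is proper, then $\pi_jR^\dagger(X)$ is the stalk of $\pi_jR(X)$ at $x_\infty$. Moreover,
\begin{align*}
\pi_jR^\dagger(X)\otimes_{\OE^\dagger}W(C^\flat)^\dagger&\cong\pi_jR_C^\dagger(X),\\
\pi_jR^\dagger(X)\otimes_{\OE^\dagger}W(C^\flat)&\cong\Ket_j(X_C;\Z_p)\otimes_{\Z_p}W(C^\flat).
\end{align*}
\end{enumerate}
All these isomorphisms are compatible with products.
\end{prop}
\begin{proof}
For a $\Q$-module $M$ in $\Mot$, consider the following $G$-equivariant lax monoidal maps:
\begin{gather}
R^\dagger(M)\longrightarrow|\bR_{\KU}(M)\otimes\bB^\dagger|\longleftarrow R(M),\label{eq:ToKU}\\
R^\dagger(M)\otimes_{R^\dagger(\Q)}R_C^\dagger(\Q)\longrightarrow R_C^\dagger(M),\label{eq:ToOC}\\
\Ket(M\otimes\Oo_C)\otimes_{\KU}R_C^\dagger(\Q)^\wedge_p\longrightarrow R_C^\dagger(M)^\wedge_p.\label{eq:FromK}
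\end{gather}
The right-hand map in \eqref{eq:ToKU} is always an equivalence modulo $p$, by Lemma~\ref{lem:Boundary}(c).

Suppose first that $M=Y$ is a smooth proper variety. By Lemma~\ref{lem:Boundary}(b), $\bR_{\ku}(Y)\otimes\bB^\dagger$ is a dualisable $\bB^\dagger$-module. By Theorem~\ref{thm:Finiteness}, it's perfect. Hence \eqref{eq:ToOC} is an equivalence by \eqref{eq:Kunneth}. In the same way, Lemma~\ref{lem:Boundary}(a) shows that the left-hand map in \eqref{eq:ToKU} is an equivalence. By Theorem~\ref{thm:Proper}(a), its target is the base change of $R(Y)$ along the restriction $\Oo(Z^\dagger)\to\OE^\dagger$. Perfectness also shows that the target of \eqref{eq:FromK} is symmetric monoidal in $Y$.

The source of \eqref{eq:FromK} is symmetric monoidal in $Y$ as well. Indeed, after choosing an isomorphism $C\cong\mathbb C$, Thomason's theorem \cite{Tho} identifies $\Ket(Y_C)$ multiplicatively with the $p$-completed topological $K$-theory of $Y(\mathbb C)$. The latter is a perfect $\KU$-module and satisfies the Künneth formula. Motives of smooth proper varieties are self-dual $\Q$-modules and closed under tensor products. So \eqref{eq:FromK} is an equivalence for $M=Y$ by \ref{par:Dualisable}.

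All functors involved are exact in $M$. By Lemma~\ref{lem:Open}, all our maps are therefore equivalences modulo $p$ for $M=X$, and $R^\dagger(X)/p$ has finitely generated homotopy groups. It remains to take homotopy groups, using Lemmas~\ref{lem:Boundary}(a) and~\ref{lem:OC}. No Tor terms appear, because $W(C^\flat)^\dagger$ and $W(C^\flat)$ are flat over $\OE^\dagger$ and over $\Z_p$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:Etale} and~\ref{thm:Proper}}

Proposition~\ref{prop:Periods} doesn't yet identify $R(X)/p^n$ with Fontaine's module, since $W(C^\flat)^H$ is much larger than $\OE$. We have to show that the periods lie in $\Our$.

\begin{proof}[Proof of Theorem~\ref{thm:Etale}]
Put $N\coloneqq\pi_j(R(X)/p^n)$ and $T\coloneqq\Ket_j(X_{\Qbar};\Z/p^n)$. By Thomason's theorem, $T\cong\Ket_j(X_C;\Z/p^n)$. We claim that the isomorphism
\[
T\otimes_{\Z_p}W(C^\flat)\cong N\otimes_{\OE}W(C^\flat)
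\]
from Proposition~\ref{prop:Periods}(a) sends $T$ into $N\otimes_{\OE}\Our$.

Let $F\subseteq\Qbar$ be a number field and put $A_F\coloneqq\pi_0(R^\dagger(F)^\wedge_p)$. By Proposition~\ref{prop:Periods}(b), $R^\dagger(F)$ is even, and there's a ring isomorphism
\[
A_F\otimes_{\OE}W(C^\flat)\cong\prod_{F\to C}W(C^\flat).
\]
By faithfully flat descent, $A_F$ is a finite étale $\OE$-algebra. Let $\sigma\colon A_F\to W(C^\flat)$ be the projection to the factor of the given embedding $F\subseteq C$. As $A_F$ is finite étale, $\sigma$ lands in $\Our$.

The functor $\Ket(-)/p^n$ commutes with filtered colimits. So every $x\in T$ comes from a class $x_F\in\Ket_j(X_F;\Z/p^n)$ for some $F$. We regard $X_F$ as a variety over $\Q$. By \eqref{eq:Kunneth}, the trace of $x_F$ is an element
\[
y\in\pi_j\bigl(R^\dagger(X_F)/p^n\bigr)\cong N\otimes_{\OE}A_F.
\]
The image of $y$ in $\pi_j(R_C^\dagger(X_F)/p^n)\cong\prod_{F\to C}N\otimes_{\OE}W(C^\flat)$ is the trace of the pullback of $x_F$ to $(X_F)_C=\coprod_{F\to C}X_C$. The period isomorphism is compatible with products, so it respects these two decompositions. Projecting to the factor of the given embedding, we see that $x$ is sent to $(\mathrm{id}\otimes\sigma)(y)$. This proves the claim.

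We obtain a $G$-equivariant map $T\otimes_{\Z_p}\Our\to N\otimes_{\OE}\Our$. It's an isomorphism, because $W(C^\flat)$ is faithfully flat over $\Our$. By \ref{par:OC}, $H$ acts trivially on $N$. Taking $H$-invariants gives $D(T)\cong N$.

These isomorphisms are compatible as $n$ varies, and all modules involved have finite length. The statement for $\Z_p$-coefficients follows by passing to the limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Cohomology}]
Consider the presheaf $V\mapsto\Ket_j(V_{\Qbar};\Z/p^n)$ on affine étale $X$-schemes. By \cite{Tho}, its sheafification vanishes for odd $j$. For $j=2r$, it's the pushforward of $\Z/p^n(r)$ along $X_{\Qbar}\to X$.

The cohomology of a sheafification is a filtered colimit, over hypercovers, of the cohomology of the sections of the presheaf. The functor $D$ extends to discrete $p$-power torsion $G$-modules, where it is exact and commutes with filtered colimits. So the claims about $\Hh_j$ follow from Theorem~\ref{thm:Etale}. To get the spectral sequence, apply $D$ to Thomason's descent spectral sequence for $X_{\Qbar}$.
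\end{proof}

It remains to prove that the periods are overconvergent. For this we use the following result. Let $\kappa\in\Ainf$ be the Teichmüller lift of the reduction of $\xi$ modulo $p$. For a $p$-complete module $P$ over $\TC^-(\Oo_C;\Z_p)$, put
\[
P_r\coloneqq\bigl(P[V]/(\kappa^rV-p)\bigr)^\wedge_p[1/\kappa].
\]
Here and in the theorem below, $\kappa$ is inverted in spectra. The map $P[1/\kappa]\to P_r$ is an equivalence modulo~$p$.

\begin{thm}[Matsumoto]\label{thm:Matsumoto}
Let $\Tt$ be a smooth proper category over $\Q_p$, and let $\indcolim_iN_i$ be the canonical presentation of $\Tt_C$ in localising motives over $\Oo_C$. Then the image of
\[
\pi_jL_{K(1)}\colim_i\TC(N_i;\Z_p)\longrightarrow\pi_j\Bigl(\colim_i\TC^-(N_i;\Z_p)[1/\kappa]\Bigr)^\wedge_p
\]
is contained in the image of $\colim_{i,r}\pi_j\bigl(\TC^-(N_i;\Z_p)_r\bigr)$.
\end{thm}

This is contained in \cite[Proposition~2.16, Theorems~3.18 and~3.25, and (3.9)]{Mat}; see the summary in \cite[\S1.4]{Mat}.

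\begin{proof}[Proof of Theorem~\ref{thm:Proper}(b)]
Put $N\coloneqq\pi_jR^\dagger(X)$ and $T\coloneqq\Ket_j(X_{\Qbar};\Z_p)$. By Proposition~\ref{prop:Periods}(b), $N$ is the stalk in question. It's finitely generated over $\OE^\dagger$, and we can view $T$ as a subgroup of $N\otimes W(C^\flat)$. We first show that
\begin{equation}\label{eq:Overconvergent}
T\subseteq N\otimes_{\OE^\dagger}W(C^\flat)^\dagger.
\end{equation}
Let $\indcolim_iM_i$ be the presentation of $X$ in $\Mot$. We can apply Theorem~\ref{thm:Matsumoto} with $N_i=M_i\otimes\Oo_C$. Put
\[
P\coloneqq\TC^-(N_i;\Z_p),\qquad P'\coloneqq T_{\ku}(M_i)\cotimes\Lambda\langle p/\mu^s\rangle\cotimes\Lambda_C.
\]
By \eqref{eq:BaseChangeOC}, there's a map $P\to P'$. We have $\kappa\equiv(\mu')^{p-1}$ modulo $p$, and $p=\mu^sU_1$ on $P'$. For large $s$, completeness therefore shows that $\kappa$ acts on $P'$ as $(\mu')^{p-1}$ times an automorphism. In particular, $\kappa$ divides a power of $\mu$ on $P'$, and $\kappa^r$ divides $p$ once $s$ is large compared to $r$. So $P\to P'$ extends to a map
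\[
P_r\longrightarrow|P'[1/\mu]|\longrightarrow R_C^\dagger(X).
\]
Since it extends the map on $P[1/\kappa]$, it's compatible with $p$-completions. The trace map $\Ket(X_C)\to R_C^\dagger(X)^\wedge_p$ factors through $L_{K(1)}\colim_i\TC(N_i;\Z_p)$. By Theorem~\ref{thm:Matsumoto}, the image of $T$ thus comes from $\pi_jR_C^\dagger(X)=N\otimes W(C^\flat)^\dagger$. This proves \eqref{eq:Overconvergent}.

The proof of Theorem~\ref{thm:Etale} shows that we also have $T\subseteq N\otimes\Our$. Decompose $N$ into cyclic modules over the discrete valuation ring $\OE^\dagger$. On torsion summands the daggers make no difference, and on free summands we use $\Our^\dagger=\Our\cap W(C^\flat)^\dagger$. We conclude that $T\subseteq N\otimes\Our^\dagger$. The resulting map
\[
T\otimes_{\Z_p}\Our^\dagger\longrightarrow N\otimes_{\OE^\dagger}\Our^\dagger
\]
is a map of finitely generated modules over a discrete valuation ring. It becomes an isomorphism after completion, so it's an isomorphism. Taking $H$-invariants gives $D^\dagger(T)\cong N$.
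\end{proof}

\end{document}
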